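\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\pl}[1]{[\![#1]\!]}
\newcommand{\Ra}{\mathcal{R}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}
\title[On the Nonlinear Balescu-Lenard Equation]{On the Nonlinear Balescu-Lenard Equation with Coulomb Interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Balescu-Lenard, Coulomb interaction, global solutions, sharp time decay}

\begin{abstract}
We construct global solutions near Maxwellian to the spatially homogeneous Balescu-Lenard equation with Coulomb interaction. They converge to equilibrium at the rate $\exp(-\lambda(t\log t)^{2/3})$. The form of this rate and the velocity weight in the smallness condition are both optimal. For the linearized equation we improve Strain's decay theorem to the sharp order, for every weight in his scale.
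\end{abstract}
\maketitle
\tableofcontents

\section{Introduction to the Nonlinear Problem}

Collisions in a spatially homogeneous plasma, together with the collective screening of the Coulomb force, are modelled by the equation of Balescu \cite{Ba} and Lenard \cite{Le}. With the physical constants set to one, the distribution $F(t,v)$, $v\in\R^3$, solves
\begin{equation}\label{BL}
\partial_tF=\nabla\cdot\int_{\R^3}{\bf B}(v,v-v^*,\nabla F)\{F_*\nabla F-F(\nabla F)_*\}\,dv^*.
\end{equation}
A star denotes evaluation at $v^*$. The collision kernel and the dispersion function are
\begin{gather*}
{\bf B}(v,v-v^*,\nabla F)=\int_{|k|\le k_0}\frac{k\otimes k}{|k|^4}\,\frac{\delta(k\cdot[v-v^*])}{|\epsilon(k,k\cdot v,\nabla F)|^2}\,dk,\\
\epsilon(k,k\cdot v,\nabla F)=1+\frac1{|k|^2}\int_{\R^3}\frac{k\cdot(\nabla F)_*}{k\cdot[v-v^*]-i0}\,dv^*.
\end{gather*}
The number $0<k_0<\infty$ is arbitrary and fixed. Small wavenumbers are not cut off.

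The small wavenumbers make the equation singular even at the Maxwellian $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$. Strain \cite{St} showed that $\epsilon(k,k\cdot v,\nabla\mu)$ comes exponentially close to zero, and that ${\bf B}(v,v-v^*,\nabla\mu)$ grows almost like $\mu^{-1}$ in some directions. He nevertheless proved decay for the linearized equation $\partial_tf+Lf=0$, which arises from $F=\mu+\sqrt\mu f$. Let $|\cdot|_0$ be the $L^2(\R^3)$ norm, let $\jb v=(1+|v|^2)^{1/2}$, and put
$$
|f|_{\ell,\vartheta}=\big|\jb v^\ell e^{\frac q4\jb v^\vartheta}f\big|_0,\qquad \ell\in\R,\quad q>0,\quad 0\le\vartheta\le2.
$$
Suppose that $\vartheta>0$, with $q<1$ if $\vartheta=2$. Then \cite[Theorem 1]{St} states that
\begin{equation}\label{strain}
|e^{-tL}f_0|_0\le Ce^{-\lambda t^p}|f_0|_{\ell,\vartheta},\qquad p=\frac\vartheta{\vartheta+1},
\end{equation}
for all $f_0$ orthogonal to $[1,v,|v|^2]\sqrt\mu$. Strain proposed this as a step toward small classical solutions of \eqref{BL}. Here we construct those solutions, and we also find the sharp form of \eqref{strain}.

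Our unknown is the relative perturbation $h$, defined by
$$
F=\mu(1+h),\qquad f=\sqrt\mu\,h.
$$
As in \eqref{strain}, we require $F$ to have the mass, momentum and energy of $\mu$:
\begin{equation}\label{mom}
\int_{\R^3}[1,v,|v|^2]\,h\,\mu\,dv=0.
\end{equation}
Let $\Omega=v\times\nabla$, and let $\Omega^\beta$ denote a product of $|\beta|$ of its components. Let $\mathcal Z^n$ be the set of operators $\partial^\alpha\Omega^\beta$ with $|\alpha|\le n$ and $|\beta|\le2$. We work in the space $X^n$ with norm
$$
\|h\|_{X^n}^2=\sum_{Z\in\mathcal Z^n}\int_{\R^3}|Zh|^2\,\frac{dv}{\jb v^2}.
$$
Write $\sigma(v)=\int{\bf B}(v,v-v^*,\nabla\mu)\mu_*\,dv^*$ for the collision frequency. A \emph{strong solution} on $[0,T]$ is a distributional solution of \eqref{BL} such that $h\in C([0,T];X^n)$, $h(t)$ satisfies \eqref{mom}, and $\jb v^{-1}\sigma^{1/2}\nabla Zh\in L^2((0,T)\times\R^3)$ for all $Z\in\mathcal Z^n$.

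\begin{theorem}\label{thm:main}
Let $n\ge2$. There are $\delta_0,\lambda,C>0$, depending only on $n$ and $k_0$, with the following property. If $h_0$ satisfies \eqref{mom} and $\|h_0\|_{X^n}\le\delta_0$, then \eqref{BL} has a unique global strong solution with $F(0)=\mu(1+h_0)$. For all $t\ge0$,
\begin{gather*}
\|h(t)\|_{X^n}\le C\|h_0\|_{X^n},\qquad \tfrac12\mu\le F(t)\le\tfrac32\mu,\\
\tfrac12{\bf B}(v,v-v^*,\nabla\mu)\le{\bf B}(v,v-v^*,\nabla F(t))\le2{\bf B}(v,v-v^*,\nabla\mu).
\end{gather*}
For $t\ge4$,
\begin{equation}\label{decay}
|f(t)|_0\le Ce^{-\lambda(t\log t)^{2/3}}\|h_0\|_{X^n}.
\end{equation}
The map $h_0\mapsto h(t)$ is Lipschitz in $X^n$, uniformly in $t$. If $n\ge4$, the solution is classical.
\end{theorem}

For the linearized equation we obtain matching upper and lower bounds. They allow every $q>0$, and they include the endpoint $\vartheta=0$.

\begin{theorem}\label{thm:lin}
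Let $\Theta(t)$ be the supremum of $|e^{-tL}f_0|_0$ over all $f_0$ orthogonal to $[1,v,|v|^2]\sqrt\mu$ with $|f_0|_{\ell,\vartheta}\le1$. There are $c,C>0$ such that, for $t\ge4$,
\begin{align*}
ce^{-C(t\log t)^p}&\le\Theta(t)\le Ce^{-c(t\log t)^p}&&\text{if }0<\vartheta\le2,\\
c(t\log t)^{-\ell}&\le\Theta(t)\le C(t\log t)^{-\ell}&&\text{if }\vartheta=0,\ \ell>0.
\end{align*}
\end{theorem}

Neither the rate nor the weight in Theorem \ref{thm:main} can be improved.

\begin{theorem}\label{thm:sharp}
Let $n\ge2$.

{\rm(a)} There are $c,C>0$ such that for each $t\ge4$ some nonzero datum in Theorem \ref{thm:main} gives $|f(t)|_0\ge ce^{-C(t\log t)^{2/3}}\|h_0\|_{X^n}$.

{\rm(b)} For large $R$ there are $h_R\in C_c^\infty(\R^3)$ satisfying \eqref{mom}, with $F_R=\mu(1+h_R)>0$, which have the following two properties. For every bounded $w\ge0$ tending to zero at infinity,
$$
\lim_{R\to\infty}\sum_{Z\in\mathcal Z^n}\int_{\R^3}w(v)|Zh_R|^2\,\frac{dv}{\jb v^2}=0.
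$$
For $F=F_R$, the integral in \eqref{BL} diverges on a nonempty open set of $v$.
\end{theorem}

The functions $\sqrt\mu\,h_R$ in (b) tend to zero in every Sobolev space $H^s$. So the collision operator is not defined on any ball of the spaces $\mu+\sqrt\mu H^s$, which are customary for the Landau equation \cite{Gu}.

The spectrum of $L$ was studied by Merchant and Liboff \cite{ML}, and its coercivity is due to Strain \cite{St}. The closest nonlinear result is that of Duerinckx and Winter \cite{DW}. They prove global well-posedness and relaxation near Maxwellian for smooth, integrable interaction potentials. Jung and Nguyen \cite{JN} extend this to a periodic box. In both works $|\epsilon|$ is bounded below, which excludes the Coulomb potential. For that potential, even local well-posedness near Maxwellian is stated as an open question in \cite{DW}, and we know of no earlier answer.

In Section \ref{sec:disp} we write \eqref{BL} in terms of integrals over the planes $\omega\cdot v=s$. Radon transforms are also used for this equation in \cite{DW,CGMT}. We then isolate the contribution of the near zeros of $\epsilon$, known in physics as the interaction through plasma waves \cite{LP}. The exponentially large factor cancels from the diffusion coefficient, which has size $|s|^{-3}$. To leading order the amplitude of $F/\mu$ cancels as well, so a perturbation changes the coefficient only by $O(|s|^{-4})$ (Lemma \ref{lem:a}). This extra power allows us to treat every nonlinear term as a source.

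We then need a linear theory for $h$ with no Gaussian weight. In this variable the friction term carries disturbances outward, to $|v|\approx(t\log t)^{1/3}$ at time $t$. Section \ref{sec:sigma} introduces a weight which expands at that speed. Its bounded increasing part is a ghost weight in the sense of Alinhac \cite{Al}. Section \ref{sec:radon} estimates the nonlocal terms. There the rotation fields supply pointwise bounds, as in Klainerman's method \cite{Kl}.

The main linear estimate is Theorem \ref{thm:max} in Section \ref{sec:lin}, and the nonlinear estimate is in Section \ref{sec:non}. Section \ref{sec:proofs} proves the three theorems above. Decay is obtained from the splitting of velocity and time used in \cite{Ca,SG,St}, where we retain the logarithm that Strain found in the dissipation. The only result about \eqref{BL} that we use without proof is his coercivity estimate, stated in \eqref{coer}.

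Throughout, $r=|v|$ and $n\ge2$ is fixed. We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ if also $B\lesssim A$.

\section{The Dispersion Function, $\epsilon(k,k\cdot v,\nabla F)$}\label{sec:disp}

In this section we derive the equation for $h$ and determine how its coefficients depend on $h$. For $\varphi$ on $\R^3$ and $\psi$ on $S^2\times\R$, define
$$
\Ra\varphi(\omega,s)=\int_{\omega\cdot v=s}\varphi,\qquad
\Ra^*\psi(v)=\int_{S^2}\psi(\omega,\omega\cdot v)\,d\omega,\qquad
\bar h=\frac{\Ra(\mu h)}{\gamma},
$$
where $\gamma(s)=\Ra\mu=(2\pi)^{-1/2}e^{-s^2/2}$. Thus $\bar h(\omega,s)$ is the mean of $h(s\omega+\cdot)$ for the standard Gaussian on $\omega^\perp$. These operations commute with $\Omega$, which acts on $\psi$ in the variable $\omega$. Moreover
\begin{equation}\label{comm}
\partial_s\bar h=\omega\cdot\overline{\nabla h},\qquad\nabla\Ra^*\psi=\Ra^*[\omega\,\partial_s\psi].
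\end{equation}

Let $\Hi\psi(s)=\mathrm{P.V.}\int\psi(\xi)(s-\xi)^{-1}d\xi$. The Plemelj formula gives
$$
\epsilon=1+|k|^{-2}(x+iy),\qquad x=\Hi\partial_s\Ra F,\qquad y=\pi\partial_s\Ra F,
$$
evaluated at $\omega=k/|k|$ and $s=\omega\cdot v$. Polar coordinates in $k$ then give
\begin{equation}\label{BJ}
{\bf B}=\int_{S^2}\omega\otimes\omega\,J(x,y)\,\delta(\omega\cdot[v-v^*])\,d\omega,\qquad
J(x,y)=\frac12\int_0^{k_0^2}\frac{\xi\,d\xi}{(\xi+x)^2+y^2}.
\end{equation}
The integral in \eqref{BL} therefore equals
\begin{equation}\label{flux}
\Ra^*[J\,\Ra F\,\omega\otimes\omega]\nabla F-F\,\Ra^*[J\,\partial_s\Ra F\,\omega].
\end{equation}

We will use the elementary identity
\begin{equation}\label{hilb}
s^M\Hi\psi=\Hi[s^M\psi]+\sum_{i=0}^{M-1}s^{M-1-i}\int_\R\xi^i\psi(\xi)\,d\xi.
\end{equation}
At $F=\mu$ we have $x=x_0:=\Hi\gamma'$. This function is smooth and even, and $x_0(0)=1$. All derivatives of $\Hi[s^M\gamma']$ are bounded, so \eqref{hilb} with $M$ large shows that
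\begin{equation}\label{x0}
\partial_s^i(x_0+s^{-2})=O(|s|^{-4-i})\quad\text{as }|s|\to\infty,\qquad i\ge0.
\end{equation}
For $F=\mu(1+h)$ introduce
$$
z=(z_1,z_2,z_3)=\big(\bar h,\ \partial_s\bar h,\ \jb s^3\Hi\partial_s(\gamma\bar h)\big),
$$
so that
$$
x=x_0+\jb s^{-3}z_3,\qquad y=\pi\gamma\{z_2-s(1+z_1)\}.
$$
Define three functions of $(s,z)$ by
$$
a=\gamma(1+z_1)J(x,y),\qquad u=\log(1+z_1),\qquad b=\frac{az_2}{1+z_1}.
$$
When $z$ comes from $h$ we have $b=a\,\partial_su$. By \eqref{flux}, equation \eqref{BL} becomes
\begin{equation}\label{eqh}
\partial_th=(\nabla-v)\cdot\big\{\Ra^*[a\,\omega\otimes\omega]\nabla h-(1+h)\Ra^*[b\,\omega]\big\}.
\end{equation}

Call $\Phi(s,z)$ \emph{admissible} if $\Phi(s,0)=0$ and $\Phi$ has a smooth extension to $\R\times\mathcal O$, holomorphic in $z$, for which each $\partial_s^i\Phi$ is bounded. Here $\mathcal O$ is some neighborhood of $0\in\mathbb C^3$.

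\begin{lemma}\label{lem:a}
Let $j(s)=a(s,0)$ and $\tilde a=a-j$. Then $j$ is even, $j\approx\jb s^{-3}$, and $|j^{(i)}|\le C_i\jb s^{-3-i}$. The function $\jb s^4\tilde a$ is admissible.
\end{lemma}

\begin{proof}
The function $J$ is positive, even in $y$, and real analytic off the segment $[-k_0^2,0]\times\{0\}$. The curve $(x_0,-\pi s\gamma)$ avoids this segment, since its second coordinate vanishes only at $s=0$. This proves the assertions on any bounded interval of $s$.

Now let $|s|$ be large and let $z$ be real with $|z|\le\frac14$. Then $-k_0^2<x<0$ by \eqref{x0}, and $|y|=\pi\gamma|s|(1+z_1-z_2/s)$. Evaluating the integral in \eqref{BJ} gives
$$
J=\frac{\pi|x|}{2|y|}+J_0,
$$
where, with $y_1=y/(k_0^2+x)$ and $y_2=y/x$,
$$
J_0=\frac12\log\frac{k_0^2+x}{-x}+\frac14\log\frac{1+y_1^2}{1+y_2^2}
+\frac{x}{2(k_0^2+x)}\frac{\arctan y_1}{y_1}-\frac{\arctan y_2}{2y_2}.
$$
Consequently
\begin{equation}\label{alarge}
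a=\frac{|x_0|}{2|s|}\Big(1+\frac{z_3}{\jb s^3x_0}\Big)\Big(1-\frac{z_2}{s(1+z_1)}\Big)^{-1}+\gamma(1+z_1)J_0.
\end{equation}

For complex $|z|\le\frac14$ we have $x/x_0=1+O(|s|^{-1})$, while $y_1,y_2$ and their $s$ derivatives are exponentially small. So \eqref{alarge} is holomorphic in $z$, and each $\partial_s^iJ_0$ grows at most polynomially. The last term of \eqref{alarge} therefore decreases rapidly, with all its $s$ derivatives.

In the first term, $|x_0|/(2|s|)=\frac12|s|^{-3}+O(|s|^{-5})$, and this expansion may be differentiated by \eqref{x0}. The other two factors equal $1$ at $z=0$. Their differences from $1$ are $O(|s|^{-1})$, with all $s$ derivatives. The lemma follows.
\end{proof}

We can now split \eqref{eqh} as $\partial_th=\cL h+\cN(h)$. The linear part is $\cL=\cA+\cK$, where
$$
\cA h=(\nabla-v)\cdot(\sigma\nabla h),\qquad\sigma=\Ra^*[j\,\omega\otimes\omega],\qquad\cK h=-\Ra^*[(\partial_s-s)(jz_2)].
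$$
Thus $Lf=-\sqrt\mu\,\cL(f/\sqrt\mu)$. The nonlinear part is
\begin{equation}\label{N}
\begin{split}
\cN(h)={}&\nabla\cdot(\Ra^*[\tilde a\,\omega\otimes\omega]\nabla h)-\Ra^*[(s\tilde a+b)\omega]\cdot\nabla h\\
&-h\,\Ra^*[(\partial_s-s)b]-\Ra^*[(\partial_s-s)(b-jz_2)].
\end{split}
\end{equation}
We study the local operator $\cA$ first.

\section{The Collision Frequency, $\sigma(v)$, and the Weight, $W(t,v)$}\label{sec:sigma}

Here we collect the properties of $\sigma$ and construct a weight for which $\cA$ is dissipative at large velocities.

As in \cite[Section 4]{St}, the matrix $\sigma$ has an eigenvalue $\lambda_1$ in the direction of $v$ and a double eigenvalue $\lambda_2$ on $v^\perp$. From $\sigma=\Ra^*[j\,\omega\otimes\omega]$ and Lemma \ref{lem:a},
$$
\lambda_1=\frac{4\pi}{r^3}\int_0^rs^2j\,ds\approx\frac{\log(2+r)}{\jb r^3},\qquad
\lambda_2=\frac{2\pi}r\int_0^r\Big(1-\frac{s^2}{r^2}\Big)j\,ds\approx\frac1{\jb r}.
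$$
In particular $\nabla\cdot(\lambda_1v)=4\pi j(r)$. For $|\alpha|\ge1$ and $e,e'\in\R^3$ we have
\begin{equation}\label{dsigma}
|e\cdot(\partial^\alpha\sigma)e'|\lesssim|\sigma^{1/2}e|\,|\sigma^{1/2}e'|,\qquad|\partial^\alpha(\lambda_1v)|\lesssim\lambda_1.
\end{equation}
The first bound follows from \eqref{comm}, $|j^{(i)}|\lesssim j$ and Cauchy-Schwarz on $S^2$; compare \cite[Lemma 2.2]{DW}. For the second, $\lambda_1v=\sigma v$ is smooth, and the formula $\lambda_1=4\pi\int_0^1\xi^2j(r\xi)\,d\xi$ gives $|r^i\lambda_1^{(i)}|\lesssim\lambda_1$.

By \eqref{comm}, the Dirichlet form $\int fLf\,dv$ is
\begin{equation}\label{E}
\cE(h)=\int_{S^2}\int_{\R^3}\mu\,j\,(\omega\cdot\nabla h-\partial_s\bar h)^2\,dv\,d\omega\le\int_{\R^3}\mu\,|\sigma^{1/2}\nabla h|^2dv.
\end{equation}
In such integrals $s=\omega\cdot v$. Strain's coercivity estimate \cite[Corollaries 2.1 and 8.2]{St}, written in terms of $h$, gives
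\begin{equation}\label{coer}
\cE(h)\gtrsim\int_{\R^3}\mu\,\{\lambda_1|\nabla h|^2+\nu h^2\}\,dv,\qquad\nu=\frac{\log(2+r)}{\jb r},
\end{equation}
whenever $h$ satisfies \eqref{mom}. We regard $L$ as the nonnegative self-adjoint operator of this closed form. The form domain is $\{f\in L^2:\sigma^{1/2}\nabla f\in L^2\}$.

For a radial weight $w$ put
$$
\jb{g,h}_w=\int_{\R^3}w\,gh\,\frac{dv}{\jb v^2},\qquad\|h\|_w^2=\jb{h,h}_w,\qquad\|h\|_{i,w}^2=\sum_{Z\in\mathcal Z^i}\|Zh\|_w^2.
$$
Let $\rho(t)$ solve
$$
\rho'=\kappa\rho^{-2}\log(2+\rho),\qquad\rho(0)=\rho_0\ge1.
$$
We fix $\kappa$ in Lemma \ref{lem:A} and $\rho_0$ in Theorem \ref{thm:max}. Until $\rho_0$ is fixed, no constant depends on it or on $t$. Define
$$
W=\phi\Big(\frac{\jb r}\rho\Big),\qquad\phi(\xi)=\frac1{\xi^3}+\frac{\sqrt\xi}{1+\sqrt\xi},
$$
and the auxiliary weights
$$
m=\min\{\jb r,\rho\},\qquad\Gamma=m^{-5/2}\jb r^{-1/2},\qquad U=W/\Gamma,\qquad V=W\jb r^{-3}.
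$$
Directly from these definitions,
\begin{equation}\label{weights}
\begin{gathered}
W\approx(\rho/m)^3,\qquad\jb r^{-3}\le\Gamma\le1,\qquad\lambda_1\lesssim\Gamma\log(2+m),\\
U\approx\rho^3\max\{1,\jb r/\rho\}^{1/2},\qquad U\le m^2\jb r^4V,\qquad V\gtrsim\rho^3\jb r^{-6}.
\end{gathered}
\end{equation}

The dissipation norm and its dual are
$$
D(h)^2=\|\sigma^{1/2}\nabla h\|_W^2+\|h\|^2_{W\Gamma\log(2+m)},\qquad D^*(G)=\sup_{D(\varphi)\le1}\jb{G,\varphi}_W.
$$
Set $D_n(h)^2=\sum_{Z\in\mathcal Z^n}D(Zh)^2$, and define $D_n^*$ in the same way. Then
\begin{equation}\label{D}
\begin{gathered}
\|h\|_{n+1,V}+\|\Omega h\|_{n,V}\lesssim D_n(h),\\
D_n^*(G)\lesssim\|G\|_{n,U},\qquad D_n^*(\partial_iG)+D_n^*(\Omega_iG)\lesssim\|G\|_{n,W\jb r^3}.
\end{gathered}
\end{equation}
Indeed, the eigenvalue bounds give $\|h\|_V+\|\nabla h\|_V+\|\Omega h\|_V\lesssim D(h)$. The dual bounds without the index $n$ follow from Cauchy-Schwarz and integration by parts, since $|\nabla W|\lesssim W$ and $\Omega W=0$. To insert $Z\in\mathcal Z^n$, note that $Z\partial_i$ is a combination of operators $\partial_lZ'$, and $[Z,\Omega_i]$ is a combination of operators $Z'$, with $Z'\in\mathcal Z^n$.

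\begin{lemma}\label{lem:A}
If $\kappa>0$ is fixed small enough, then
$$
\jb{h,h}_{\partial_tW}+2\jb{\cA h,h}_W\le-cD(h)^2+C\|h\|_{W\Gamma}^2.
$$
\end{lemma}

\begin{proof}
Put $\xi=\jb r/\rho$ and $\theta=\xi\phi'(\xi)/\phi(\xi)$. Since
$$
\xi\phi'(\xi)=-\frac3{\xi^3}+\frac{\sqrt\xi}{2(1+\sqrt\xi)^2},
$$
we have $-3\le\theta\le\frac12$ everywhere, and $\theta\ge\frac1{10}\xi^{-1/2}$ for $\xi\ge4$. The gradient of $W\jb v^{-2}$ is $(\theta-2)W\jb v^{-4}v$. Integration by parts gives
\begin{align*}
2\jb{\cA h,h}_W={}&-2\|\sigma^{1/2}\nabla h\|_W^2-2\jb{(\theta-2)\jb v^{-2}\lambda_1v\cdot\nabla h,h}_W\\
&+\big\langle\{4\pi j(r)+(\theta-2)\lambda_1r^2\jb r^{-2}\}h,h\big\rangle_W.
\end{align*}
Use Young's inequality in the second term, together with $j(r)+\lambda_1\jb r^{-2}\lesssim\Gamma$. We obtain
$$
2\jb{\cA h,h}_W\le-\|\sigma^{1/2}\nabla h\|_W^2-\tfrac32\|h\|^2_{W\lambda_1}+C\|h\|_{W\Gamma}^2.
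$$

Next, $\partial_tW=-\kappa\rho^{-3}\log(2+\rho)\,\theta W$. Where $\xi\le4$, this is at most $C\kappa\lambda_1W$, and there $\lambda_1\approx\Gamma\log(2+m)$. Where $\xi\ge4$, it is at most $-\frac\kappa{10}W\Gamma\log(2+m)$. It suffices to take $C\kappa\le\frac12$.
\end{proof}

The error $\|h\|^2_{W\Gamma}$ is smaller than the dissipation by a logarithm at large velocities. The next section shows that $\cK$ produces an error of the same kind.

\section{The Radon Transforms, $\bar h$ and $\Ra^*\psi$}\label{sec:radon}

This section contains all of our estimates for the nonlocal operations. For functions on $S^2\times\R$ we use the norms
$$
\pl\psi_w^2=\int_{S^2}\int_\R w(|s|)\psi^2\,ds\,d\omega,\qquad\pl\psi_{i,w}^2=\sum_{l\le i,\ |\beta|\le2}\pl{\partial_s^l\Omega^\beta\psi}_w^2.
$$
A weight is \emph{moderate} if $w(r)\le C\jb{r-r'}^Cw(r')$ for all $r,r'\ge0$. The weights $W,U,V$ and their products with powers of $\jb r$ are moderate, uniformly in $\rho$.

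\begin{lemma}\label{lem:z}
If $w$ is moderate, then $\pl{\bar h}_w\lesssim\|h\|_w$ and $\pl{\bar h}_{i,w}\lesssim\|h\|_{i,w}$. If $h$ satisfies \eqref{mom}, then
$$
\pl z_{n-1,W}\lesssim\|h\|_{n,W},\qquad\pl z_{n,V}\lesssim D_n(h).
$$
\end{lemma}

\begin{proof}
Jensen's inequality and Fubini's theorem give
$$
\pl{\bar h}_w^2\le\int_{\R^3}h^2\mu\,\Ra^*[w/\gamma]\,dv=\int_{\R^3}h^2\,\frac2r\int_0^rw(s)e^{(s^2-r^2)/2}\,ds\,dv.
$$
Since $r^2-s^2\ge r(r-s)$, the factor multiplying $h^2$ is at most $Cw(r)\jb r^{-2}$. This proves the first bound, and the second follows by \eqref{comm}. Together with \eqref{D}, they give the claims for $z_1$ and $z_2$.

For $z_3$, put $\psi=\partial_s(\gamma\bar h)$. By \eqref{mom}, $\int s^l\psi\,ds=0$ for $l=0,1,2$ and every $\omega$. Hence $s^3\Hi\psi=\Hi[s^3\psi]$ by \eqref{hilb}. The operator $\Hi$ is bounded on $L^2(\R)$ and commutes with $\partial_s$ and $\Omega$. Using the decay of $\gamma$, we get
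\begin{equation}\label{z3}
\pl{z_3}_{i,1}\lesssim\pl\psi_{i,1}+\pl{s^3\psi}_{i,1}\lesssim\pl{\bar h}_{i+1,\jb s^{-6}}\lesssim\|h\|_{i+1,\jb r^{-6}}.
\end{equation}
Now $V\le W\lesssim\rho^3$ and $\rho^3\jb r^{-6}\lesssim V$. Therefore $\pl{z_3}_{i,W}\lesssim\|h\|_{i+1,V}$. Take $i=n-1$ and $i=n$.
\end{proof}

We need two facts about $\Ra^*$. Averaging over circles of a fixed radius is a contraction on $L^2(S^2)$. Hence
\begin{equation}\label{R1}
\|\Ra^*\psi(r\,\cdot)\|_{L^2(S^2)}\le2\pi\int_{-1}^1\|\psi(\cdot,r\xi)\|_{L^2(S^2)}\,d\xi.
\end{equation}
Also, for every nonincreasing $w\ge0$,
\begin{equation}\label{R2}
\int_{\R^3}w(r)\,|\Ra^*\partial_s\psi|^2\,dv\le8\pi^2\pl\psi_w^2.
\end{equation}
To see this, recall that the Fourier transform of $\Ra\varphi(\omega,\cdot)$ is the restriction of $\hat\varphi$ to $\R\omega$. Plancherel's theorem then gives the classical identity $\iint|\partial_s\Ra\varphi|^2ds\,d\omega=8\pi^2\int\varphi^2dv$. If $\varphi$ is supported in $\{r\le R\}$, then $\Ra\varphi$ is supported in $\{|s|\le R\}$. So duality proves \eqref{R2} for $w={\bf1}_{[0,R]}$, $0<R\le\infty$. A general $w$ is a superposition of these.

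The nonlocal terms will be put in the form
$$
\cM(\psi_1,\psi_2)=\Ra^*\big[\partial_s(\jb s^{-2}\psi_1)+\jb s^{-3}\psi_2\big].
$$

\begin{lemma}\label{lem:M}
We have $\|\cM(\psi_1,\psi_2)\|_{n,U}\lesssim\pl{\psi_1}_{n,V}+\pl{\psi_2}_{n,V}$. Moreover
\begin{equation}\label{K}
\|\partial^\alpha\cK h\|_U\lesssim\sum_{|\alpha'|\le|\alpha|}D(\partial^{\alpha'}h).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{weights}, $U\jb r^{-2}$ is comparable to a nonincreasing function. So \eqref{R2} gives
$$
\|\Ra^*\partial_s\psi\|_U\lesssim\pl\psi_{U\jb s^{-2}}.
$$
We also have $U(r)\lesssim|\xi|^{-1/2}U(r|\xi|)$ for $0<|\xi|\le1$. Then \eqref{R1}, Minkowski's inequality and the substitution $s=r\xi$ give
$$
\|\Ra^*\psi\|_U\lesssim\int_{-1}^1|\xi|^{-3/4}d\xi\ \pl\psi_U\lesssim\pl\psi_U.
$$
Since $U\jb s^{-6}\le V$, these two bounds and \eqref{comm} yield
$$
\|\partial^\alpha\cM(\psi_1,\psi_2)\|_U\lesssim\sum_{l\le|\alpha|}\big(\pl{\partial_s^l\psi_1}_V+\pl{\partial_s^l\psi_2}_V\big).
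$$
The first claim follows because $\cM$ commutes with $\Omega$. For the second, write
\begin{equation}\label{KM}
-\cK h=\cM\big(\jb s^2j\,(z_2-sz_1),\ \jb s^3(sj)'z_1\big).
\end{equation}
By Lemma \ref{lem:a}, the coefficients of $z_1$ and $z_2$ are bounded with all their derivatives. Now apply \eqref{comm} and the first bound of Lemma \ref{lem:z} with $w=V$.
\end{proof}

The last lemma of this section handles products.

\begin{lemma}\label{lem:prod}
We have $\|h\|_{L^\infty}\lesssim\|h\|_{X^n}$. If $w$ is moderate, then
\begin{align}
\|hg\|_{n,w}&\lesssim\|h\|_{X^n}\|g\|_{n,w},\label{prod1}\\
\big\|\jb v\,\Ra^*[\jb s^{-2}\psi]\,g\big\|_{n,w}&\lesssim\rho^{-1}\pl\psi_{n-1,W}\|g\|_{n,w}.\label{prod2}
\end{align}
\end{lemma}

\begin{proof}
Let $N_ih(r)=\sum_{|\alpha|\le i}\|(\partial^\alpha h)(r\,\cdot)\|_{H^2(S^2)}$. For $l=0,1,\dots$ put
$$
[h]_l^2=\int_l^{l+1}(N_nh)^2\,\frac{r^2dr}{\jb r^2},\qquad\text{so that}\qquad\|h\|_{n,w}^2\approx\sum_lw(l)[h]_l^2.
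$$
We have $|\partial_rN_ih|\lesssim N_{i+1}h$. Since $H^2(S^2)$ is an algebra contained in $L^\infty(S^2)$, we also have
$$
|h|\lesssim N_0h,\qquad N_n(hg)\lesssim\sum_{i=0}^nN_ih\,N_{n-i}g.
$$
For $l\ge1$ and $i<n$, the one-dimensional Sobolev inequality gives $N_ih\lesssim[h]_l$ on $[l,l+1]$. For $l=0$, regard $N_ih$ as a radial function on the unit ball. Then $[h]_0$ controls its norm in $H^1\subset L^6$ for $i<n$. As $n\ge2$, it also controls $N_0h$ in $W^{1,6}\subset L^\infty$. In both cases $|h|\lesssim[h]_l$ on the shell, and H\"older's inequality gives $[hg]_l\lesssim[h]_l[g]_l$. Therefore
$$
\|hg\|_{n,w}\lesssim\sup_l\,[h]_l\,\|g\|_{n,w}.
$$
This proves the $L^\infty$ bound and \eqref{prod1}.

Now take $h=\jb v\Ra^*\tilde\psi$ with $\tilde\psi=\jb s^{-2}\psi$. By \eqref{R1} and Cauchy-Schwarz,
$$
r\,N_0(\Ra^*\tilde\psi)(r)\lesssim\int_\R\|\tilde\psi(\cdot,s)\|_{H^2(S^2)}\,ds\lesssim\pl\psi_{0,\jb s^{-2}}.
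$$
For $1\le|\alpha|\le n$, \eqref{comm} and \eqref{R2} with $w=1$ give $|\partial^\alpha\Omega^\beta\Ra^*\tilde\psi|_0\lesssim\pl{\tilde\psi}_{n-1,1}$. Hence $\sup_l[h]_l\lesssim\pl\psi_{n-1,\jb s^{-2}}$. Since $\jb s^{-2}\lesssim\rho^{-2}W$, we obtain \eqref{prod2}.
\end{proof}

\section{The Linear Operator, $\cL$}\label{sec:lin}

We now combine Lemma \ref{lem:A}, \eqref{K} and \eqref{coer} into a linear estimate that is uniform in time. For $0<T<\infty$ define
$$
\|h\|_{\cX_T}=\sup_{0\le t\le T}\|h\|_{n,W}+\Big(\int_0^TD_n(h)^2dt\Big)^{1/2},\qquad\|G\|_{\cS_T}=\Big(\int_0^TD_n^*(G)^2dt\Big)^{1/2}.
$$
The Banach space $\cX_T$ consists of all $h\in C([0,T];X^n)$ with finite norm which satisfy \eqref{mom} at each time. The space $\cS_T$ consists of all $G$ with finite norm which satisfy \eqref{mom}, read as a duality pairing, at almost every time.

\begin{theorem}\label{thm:max}
Fix $\rho_0$ large enough. Let $h_0\in X^n$ satisfy \eqref{mom} and let $G\in\cS_T$. Then the problem $\partial_th=\cL h+G$, $h(0)=h_0$, has a unique solution in $\cX_T$, and
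\begin{equation}\label{max}
\|h\|_{\cX_T}\le C_1\big(\|h_0\|_{X^n}+\|G\|_{\cS_T}\big)
\end{equation}
with $C_1$ independent of $T$. If we assume only that $\jb v^{-1}h_0\in L^2$ and that $h_0$ satisfies \eqref{mom}, then $h=\mu^{-1/2}e^{-tL}(\sqrt\mu h_0)$ satisfies
\begin{equation}\label{max0}
|\jb v^{-1}h(t)|_0\le C_1|\jb v^{-1}h_0|_0,\qquad t\ge0.
\end{equation}
\end{theorem}

\begin{proof}
We first construct the solution, allowing constants to depend on $T$ and $\rho_0$. Then $W\approx1$. Let $H=L^2(\jb v^{-2}dv)$ and $\mathcal V=\{h\in H:\sigma^{1/2}\nabla h\in H\}$. The form of $\cA$ is bounded on $\mathcal V$ and satisfies G\aa rding's inequality, because $\lambda_1r^2$ is bounded. Also $ZG\in L^2(0,T;\mathcal V')$ for $Z\in\mathcal Z^n$. Lions' theorem \cite[Chapter 3]{LM} gives a unique solution of $\partial_th=\cA h+G$ in $C([0,T];H)\cap L^2(0,T;\mathcal V)$, together with the energy identity.

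Each $Zh$ lies in the same class. This follows by difference quotients, using \eqref{dsigma} for translations and the invariance of $\cA$ for rotations. By \eqref{K}, $\cK$ is bounded from $\mathcal V$ to $H$, and likewise with derivatives. It can therefore be added by Picard iteration on short intervals of a fixed length. Testing against $[1,v,|v|^2]\mu$ shows that \eqref{mom} persists. When $G=0$, the function $\sqrt\mu h$ is a variational solution of $\partial_tf+Lf=0$, so it is the semigroup solution.

We turn to the uniform bounds. For $0\le i\le n$ put
$$
E_i=\sum_{|\alpha|=i}\|\partial^\alpha h\|_W^2,\qquad\cD_i=\sum_{|\alpha|=i}D(\partial^\alpha h)^2,\qquad\mathcal G_i=\sum_{|\alpha|=i}D^*(\partial^\alpha G)^2.
$$
The commutator $[\partial^\alpha,\cA]h$ is a combination of terms
$$
\nabla\cdot\big((\partial^{\alpha-\alpha'}\sigma)\nabla\partial^{\alpha'}h\big)-\partial^{\alpha-\alpha'}(\lambda_1v)\cdot\nabla\partial^{\alpha'}h,\qquad\alpha'<\alpha.
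$$
By \eqref{dsigma} and \eqref{weights}, the $D^*$ norm of each is at most $CD(\partial^{\alpha'}h)$. For $\cK$ we use \eqref{K} and
$$
|\jb{\partial^\alpha\cK h,\partial^\alpha h}_W|\le\|\partial^\alpha\cK h\|_U\|\partial^\alpha h\|_{W\Gamma}.
$$
Lemma \ref{lem:A} and Young's inequality now give
$$
E_i'+c\cD_i\le C\sum_{|\alpha|=i}\|\partial^\alpha h\|_{W\Gamma}^2+C\sum_{l<i}\cD_l+C\mathcal G_i.
$$
If $\rho_0\ge R\ge2$, then
$$
\Gamma\le\frac{\Gamma\log(2+m)}{\log R}+{\bf1}_{r\le R}.
$$
Fix $R$ so large that the first term on the right is absorbed by $c\cD_i$. For $i\ge1$, the contribution of $\{r\le R\}$ is at most $C\cD_{i-1}$. For $i=0$ it is at most $C\rho^3\cE(h)$, by \eqref{coer}. Thus
\begin{align}
E_0'+c\cD_0&\le C\rho^3\cE(h)+C\mathcal G_0,\label{E0}\\
E_i'+c\cD_i&\le C\sum_{l<i}\cD_l+C\mathcal G_i,\qquad1\le i\le n.\label{Ei}
\end{align}

It remains to control $\rho^3\cE(h)$. The energy identity in $L^2(\mu\,dv)$ gives
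$$
\frac d{dt}\Big(\rho^3\int\mu h^2\Big)+2\rho^3\cE(h)=2\rho^3\jb{G,\varphi}_W+3\kappa\log(2+\rho)\int\mu h^2,
$$
where $\varphi=\mu\jb v^2h/W$. Since $W^{-1}\lesssim\rho^{-3}\jb v^3$, we have $\int\mu h^2\lesssim\rho^{-3}\cD_0$. For the same reason, and by \eqref{coer},
$$
D(\varphi)^2\lesssim\rho^{-3}\int\mu^{3/2}(h^2+|\nabla h|^2)\,dv\lesssim\rho^{-3}\cE(h).
$$
Hence
\begin{equation}\label{core}
\frac d{dt}\Big(\rho^3\int\mu h^2\Big)+\rho^3\cE(h)\le C\mathcal G_0+C\frac{\log(2+\rho)}{\rho^3}\cD_0.
\end{equation}
No constant in \eqref{E0} or \eqref{core} depends on $\rho_0\ge R$. Add a fixed multiple of \eqref{core} to \eqref{E0} to remove the term $\rho^3\cE(h)$. Then fix $\rho_0$ so large that the last term of \eqref{core} is absorbed. After integration in time,
$$
\sup_{[0,T]}E_0+\int_0^T\cD_0\,dt\lesssim E_0(0)+\int_0^T\mathcal G_0\,dt.
$$
No derivatives of the data were used, so this proves \eqref{max0}. Induction in \eqref{Ei} bounds the derivatives $\partial^\alpha h$. Finally, $\Omega^\beta h$ solves the same problem with data $\Omega^\beta h_0$ and $\Omega^\beta G$, and these satisfy \eqref{mom}. Summing over $\beta$ gives \eqref{max}.
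\end{proof}

\section{The Nonlinear Operator, $\cN(h)$}\label{sec:non}

In this section we show that $\cN$ maps a small ball of $\cX_T$ into $\cS_T$ and is quadratic there. The dependence of the coefficients on $h$ is handled by power series in the space $\cB$ with norm
$$
\|\psi\|_\cB=\sup_{0\le t\le T}\pl\psi_{n-1,W}+\Big(\int_0^T\pl\psi_{n,V}^2\,dt\Big)^{1/2}.
$$
All constants below are independent of $T$.

\begin{lemma}\label{lem:alg}
Let $\Phi$ be admissible, and write $\Phi[h]=\Phi(s,z)$ with $z$ computed from $h$. For $h,g$ in a small ball of $\cX_T$,
$$
\|\Phi[h]-\Phi[g]\|_{L^\infty}\lesssim\|\Phi[h]-\Phi[g]\|_\cB\lesssim\|h-g\|_{\cX_T}.
$$
If $\nabla_z\Phi(s,0)=0$, the right side may be multiplied by $\|h\|_{\cX_T}+\|g\|_{\cX_T}$.
\end{lemma}

\begin{proof}
For moderate $w$, the Sobolev inequality in $s$ gives
$$
\sup_sw(|s|)^{1/2}\|\partial_s^l\psi(\cdot,s)\|_{H^2(S^2)}\lesssim\pl\psi_{l+1,w}.
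$$
Since $W\gtrsim1$ and $n\ge2$, it follows that $\cB\subset L^\infty$.

We claim that $\|\psi\tilde\psi\|_\cB\lesssim\|\psi\|_\cB\|\tilde\psi\|_\cB$. Consider a term $\partial_s^l\psi\,\partial_s^{l'}\tilde\psi$ from the Leibniz rule, where by symmetry $l\le l'$. In the variable $\omega$ use that $H^2(S^2)$ is an algebra. If $l+l'\le n-1$ or $l=0$, then $l\le n-2$. The first factor is then bounded in $L^\infty_sH^2_\omega$ by $C\pl\psi_{n-1,W}$, and the second carries the weight. In the remaining case $l+l'=n$ and $l,l'\le n-1$, and only the weight $V$ occurs. Put the first factor in $L^2_s$, and $V^{1/2}$ times the second in $L^\infty_s$. This gives the bound $C\pl\psi_{n-1,W}\pl{\tilde\psi}_{n,V}$ and proves the claim.

By Cauchy's estimates, $\Phi=\sum_{|\alpha|\ge1}c_\alpha(s)z^\alpha$ with $\|c_\alpha\|_{W^{n,\infty}}\le C^{|\alpha|}$. Multiplication by $c_\alpha$ has norm at most $C\|c_\alpha\|_{W^{n,\infty}}$ on $\cB$. By Lemma \ref{lem:z}, the linear map $h\mapsto z$ is bounded from $\cX_T$ to $\cB^3$. The series therefore converges absolutely in $\cB$ on a small ball. Estimating the difference term by term gives both assertions.
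\end{proof}

\begin{lemma}\label{lem:N}
There are $\delta_1,C_2>0$ such that $\cN$ maps the ball of radius $\delta_1$ in $\cX_T$ into $\cS_T$, with $\cN(0)=0$ and
$$
\|\cN(h)-\cN(g)\|_{\cS_T}\le C_2\big(\|h\|_{\cX_T}+\|g\|_{\cX_T}\big)\|h-g\|_{\cX_T}.
$$
\end{lemma}

\begin{proof}
We write each of the first three terms of \eqref{N} as a sum of bounded bilinear maps $\cB\times\cX_T\to L^2_tD_n^*$ evaluated at $(\psi,h)$. In each case $\psi$ is a polynomial in $\omega$ times $\Phi[h]$, with $\Phi$ admissible. Lemma \ref{lem:alg} then gives the stated estimate for these terms.

To separate radial and angular derivatives, define
$$
Y_0=\jb v^{-1}v\cdot\nabla,\qquad(Y_1,Y_2,Y_3)=\jb v^{-1}(\nabla-v\times\Omega),\qquad(\zeta_0,\dots,\zeta_3)=(s,\omega).
$$
The identity $v\times\Omega=v(v\cdot\nabla)-r^2\nabla$ and \eqref{D} give
\begin{equation}\label{Y}
\omega\cdot\nabla h=\jb v^{-1}\sum_{i=0}^3\zeta_iY_ih\quad\text{at }s=\omega\cdot v,\qquad\|Y_ih\|_{n,V}\lesssim D_n(h).
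\end{equation}

\emph{The first term.} Let $Y_i^*$ be the formal adjoint of $Y_i$ in $L^2(dv)$. By \eqref{Y}, this term equals $-\sum_{i,l}Y_i^*G_{il}$, where
$$
G_{il}=\jb v^{-2}\Ra^*[\jb s^{-2}\psi_{il}]\,Y_lh,\qquad\psi_{il}=\jb s^2\zeta_i\zeta_l\tilde a.
$$
Lemma \ref{lem:a} shows that $\psi_{il}$ has the required form. Each $Y_i$ is a combination of the components of $\nabla$ and $\Omega$. Its coefficients stay bounded after applying any $Z\in\mathcal Z^n$. So \eqref{D}, \eqref{prod2} and \eqref{Y} give
$$
D_n^*(Y_i^*G_{il})\lesssim\|G_{il}\|_{n,W\jb r^3}\lesssim\|\jb v^3G_{il}\|_{n,V}\lesssim\pl{\psi_{il}}_{n-1,W}D_n(h).
$$

\emph{The second term.} It equals $-\sum_lG_l$, where
$$
G_l=\jb v^{-1}\Ra^*[\jb s^{-2}\psi_l]\,Y_lh,\qquad\psi_l=\jb s^2\zeta_l(s\tilde a+b).
$$
Both $\jb s^4\tilde a$ and $\jb s^3b$ are admissible, so $\psi_l$ has the required form. By \eqref{weights}, $U\le\rho^2\jb r^4V$. The factor $\rho^{-1}$ in \eqref{prod2} therefore gives
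$$
D_n^*(G_l)\lesssim\|G_l\|_{n,U}\lesssim\rho\,\|\jb v^2G_l\|_{n,V}\lesssim\pl{\psi_l}_{n-1,W}D_n(h).
$$

\emph{The third term.} Since $b=(j+\tilde a)\partial_su$, we have
$$
(\partial_s-s)b=\partial_s(b-sju)+(sj)'u-s\tilde a\,\partial_su.
$$
Thus $\Ra^*[(\partial_s-s)b]=\cM(\Phi_1[h],\Phi_2[h])$, where
$$
\Phi_1=\jb s^2(b-sju),\qquad\Phi_2=\jb s^3\Big((sj)'u-\frac{s\tilde az_2}{1+z_1}\Big).
$$
These functions are admissible by Lemma \ref{lem:a}. By \eqref{D}, \eqref{prod1} and Lemma \ref{lem:M},
$$
D_n^*\big(h\,\cM(\psi,\tilde\psi)\big)\lesssim\|h\|_{n,W}\big(\pl\psi_{n,V}+\pl{\tilde\psi}_{n,V}\big).
$$
In each of the three bounds, one factor is controlled in $L^\infty_t$ and the other in $L^2_t$, as required.

\emph{The fourth term.} The parts of $\Phi_1$ and $\Phi_2$ which are linear in $z$ are exactly the arguments of $\cM$ in \eqref{KM}. So this term equals $-\cM(\tilde\Phi_1[h],\tilde\Phi_2[h])$, where $\tilde\Phi_i$ is $\Phi_i$ minus its linear part. Lemma \ref{lem:M} and the last assertion of Lemma \ref{lem:alg} give the estimate.

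It remains to check \eqref{mom}. Take $\delta_1$ so small that $|h|\le\frac12$, and put $\chi=\log(1+h)$. The weak form of the right side of \eqref{eqh} is
\begin{equation}\label{weak}
\int\mu\varphi\,\{\cL h+\cN(h)\}\,dv=-\int_{S^2}\int_{\R^3}Fa\,(\omega\cdot\nabla\varphi)(\omega\cdot\nabla\chi-\partial_su)\,dv\,d\omega.
\end{equation}
On each plane $\omega\cdot v=s$ the coefficient $a$ is constant, and
\begin{equation}\label{plane}
\int_{\omega\cdot v=s}F\,(\omega\cdot\nabla\chi-\partial_su)=\gamma z_2-\gamma(1+z_1)\partial_su=0.
\end{equation}
For $\varphi=1,v_i,|v|^2$ the function $\omega\cdot\nabla\varphi$ is also constant on the plane, so \eqref{weak} vanishes. The same argument applies to $\cL h$. Hence $\cN(h)$ satisfies \eqref{mom}.
\end{proof}

\section{Global Existence, Decay and Sharpness}\label{sec:proofs}

We can now prove the theorems of the introduction. Both decay estimates use the following observation. Suppose that $S(t)\approx\int\mu h^2dv=|f(t)|_0^2$, and that
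$$
S'\le-c\int\mu\nu h^2\,dv,\qquad\sup_t|\jb v^{-1}h(t)|_0\le\Lambda.
$$
For $R\ge2$ we have $\nu\gtrsim R^{-1}\log R$ on $\{r\le R\}$, and $\int_{r>R}\mu h^2\lesssim R^2e^{-R^2/2}\Lambda^2$. Hence
$$
S'\le-c\,\frac{\log R}R\big(S-CR^2e^{-R^2/2}\Lambda^2\big).
$$
Gronwall's inequality gives
\begin{equation}\label{split}
|f(t)|_0\lesssim e^{-ct(\log R)/R}|f(0)|_0+Re^{-R^2/4}\Lambda,\qquad R\ge2.
\end{equation}
From now on we write $\tau=t\log t$ for $t\ge4$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Decrease $\delta_1$ so that $4C_1C_2\delta_1\le1$, and let $\delta_0\le\delta_1/(4C_1)$. Send $g\in\cX_T$ to the solution of $\partial_th=\cL h+\cN(g)$ with $h(0)=h_0$. By Theorem \ref{thm:max} and Lemma \ref{lem:N}, this map preserves the closed ball of radius $\delta_1$ and has Lipschitz constant at most $\frac12$ there. Its fixed point satisfies
$$
\|h\|_{\cX_T}\le2C_1\|h_0\|_{X^n}\le\delta_1/2,
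$$
and depends on $h_0$ with Lipschitz constant $2C_1$. The fixed points for different $T$ agree, so they define a global strong solution.

Let $g$ be another strong solution with the same datum. The function $T\mapsto\|g\|_{\cX_T}$ is continuous, and its limit at $T=0$ is at most $\delta_1/2$. As long as it is at most $\delta_1$ we have $g=h$ on $[0,T]$, and then it is at most $\delta_1/2$. Thus $g=h$ on the whole interval of existence of $g$.

After decreasing $\delta_0$, Lemmas \ref{lem:a}, \ref{lem:prod} and \ref{lem:alg} make $h$, $z_1$ and $\tilde a/j$ uniformly as small as we wish. This gives the bounds on $F$, and also $a\ge j/2$. The ratio of $J$ to its Maxwellian value is $a/(j(1+z_1))$, so \eqref{BJ} gives the bounds on ${\bf B}$.

The coefficients $\tilde a$ and $b$ are continuous in time for the norm $\pl\cdot_{n-1,1}$, since they are uniformly convergent series in $z$. By \eqref{comm}, \eqref{R1} and \eqref{R2}, the expression in braces in \eqref{eqh} then lies in $C_tH^n_{\rm loc}$. If $n\ge4$, it follows that $\nabla^2h$ and $\partial_th$ are continuous, so the solution is classical.

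For the decay we use the relative entropy
$$
S=\int\mu\,\{(1+h)\log(1+h)-h\}\,dv\approx\int\mu h^2\,dv.
$$
The chain rule applies, because $|h|\le\frac12$ and $\partial_th\in L^2(0,T;L^2(\mu\,dv))$. Take $\varphi=\chi=\log(1+h)$ in \eqref{weak} and use \eqref{plane}. Since $Fa\ge\frac14\mu j$,
$$
-S'=\iint Fa\,(\omega\cdot\nabla\chi-\partial_su)^2\ge\frac14\iint\mu j\,(\omega\cdot\nabla\chi-\partial_su)^2\ge\frac14\cE(\chi).
$$
The last step holds because, on each plane, the Gaussian mean $\partial_s\bar\chi$ is the constant closest to $\omega\cdot\nabla\chi$.

Let $P$ be the orthogonal projection of $L^2(\mu\,dv)$ onto the span of $1,v,|v|^2$. Then $\cE(\chi)=\cE(\chi-P\chi)$. Also $P\chi=P(\chi-h)$ and $|\chi-h|\lesssim h^2$. So \eqref{coer} and Cauchy-Schwarz give
$$
\int\mu\nu h^2\lesssim\int\mu\nu\chi^2\lesssim\cE(\chi)+\Big(\int\mu\jb v^2h^2\Big)^2\lesssim\cE(\chi)+\|h\|_{L^\infty}^2\int\mu\nu h^2.
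$$
The last term is absorbed when $\delta_0$ is small. Thus \eqref{split} holds with $\Lambda=C\|h_0\|_{X^n}$. The choice $R=2\tau^{1/3}$ gives \eqref{decay}.
\end{proof}

For the remaining proofs, let $\varphi_1,\dots,\varphi_5$ be the functions $1,v_1,v_2,v_3,|v|^2$. Choose $e_i\in C_c^\infty(\{r<1\})$ with $\int e_i\varphi_l\sqrt\mu\,dv=\delta_{il}$, and put
$$
\Pi g=g-\sum_{i=1}^5e_i\int g\,\varphi_i\sqrt\mu\,dv.
$$
This is a bounded projection of $L^2$ onto the orthogonal complement of $[1,v,|v|^2]\sqrt\mu$. It changes a function only in the unit ball. We also fix $\eta\in C_c^\infty((-1,1))$ with $0\le\eta\le1$ and $\eta(0)=1$.

\begin{proof}[Proof of Theorem \ref{thm:lin}]
Let $g\in L^2$ be supported in $\{r\le R\}$, where $R\ge2$. By \eqref{coer} and \eqref{max0}, the solution $e^{-tL}\Pi g$ satisfies \eqref{split} with $\Lambda=Ce^{R^2/4}|g|_0$. Using the radius $2R$ there, we get
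\begin{equation}\label{piece}
|e^{-tL}\Pi g|_0\lesssim\big(e^{-ct(\log R)/R}+e^{-R^2/2}\big)|g|_0.
\end{equation}

If $\vartheta>0$, write $f_0=\Pi(f_0{\bf1}_{r\le R})+\Pi(f_0{\bf1}_{r>R})$. Since $e^{-tL}$ is a contraction,
$$
\Theta(t)\lesssim e^{-ct(\log R)/R}+e^{-R^2/2}+e^{-qR^\vartheta/8}.
$$
The choice $R=2\tau^{1/(\vartheta+1)}$ gives the upper bound.

If $\vartheta=0$, split $f_0$ at the radii $R_i=2^i\sqrt t$, $i\ge0$, and apply \eqref{piece} to each piece. Since $\log R_i\ge\frac12\log t$,
$$
\Theta(t)\lesssim e^{-c\sqrt t}+\sum_{i\ge1}R_i^{-\ell}\big(e^{-c\tau/R_i}+e^{-R_i^2/2}\big)\lesssim\tau^{-\ell}.
$$

For the lower bounds take $f_R=\eta(r-R)v_1v_2/r^2$ with $R\ge2$. It is orthogonal to $[1,v,|v|^2]\sqrt\mu$ by parity. By \eqref{E},
$$
\int f_RLf_R\,dv\le\big|\sigma^{1/2}(\nabla f_R+\tfrac12vf_R)\big|_0^2\lesssim\frac{\log R}R|f_R|_0^2.
$$
Jensen's inequality for the spectral measure of $f_R$ now gives
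\begin{equation}\label{lower}
|e^{-tL}f_R|_0\ge e^{-Ct(\log R)/R}|f_R|_0.
\end{equation}
If $\vartheta>0$, then $|f_R|_{\ell,\vartheta}\lesssim e^{CR^\vartheta}|f_R|_0$, and we take $R=2\tau^{1/(\vartheta+1)}$. If $\vartheta=0$, then $|f_R|_{\ell,0}\lesssim R^\ell|f_R|_0$, and we take $R=\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
(a) Fix $t\ge4$, and let $h_0=\varepsilon f_R/\sqrt\mu$ with $R=2\tau^{1/3}$. Then $\|h_0\|_{X^n}\lesssim\varepsilon e^{R^2}|f_R|_0$. By Theorem \ref{thm:max} and Lemma \ref{lem:N}, the nonlinear solution satisfies
$$
|f(t)-\varepsilon e^{-tL}f_R|_0\lesssim\|h_0\|_{X^n}^2.
$$
The claim follows from \eqref{lower} once $\varepsilon>0$ is small enough, depending on $t$.

(b) We create a bump on the tail of $\Ra F$, the configuration behind the classical instability of Penrose \cite{Pe}. With $0<\varepsilon_R<1$ to be chosen, put
$$
g_R=-(1-\varepsilon_R)\eta(r-R)+\tfrac12\eta(r-R-2)\frac{v_3}r,\qquad h_R=\mu^{-1/2}\Pi(\sqrt\mu\,g_R).
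$$
The functions $g_R$ are bounded in $X^n$ and supported in $\{R-1\le r\le R+3\}$. The corrections $h_R-g_R$ are supported in the unit ball and tend to zero with all derivatives. This proves the stated limit, and also that $F=F_R$ is positive for large $R$.

For $r>1$ we can write $F=F_0(r)+F_1(r)v_3/r$. Here $F_0(R)=\varepsilon_R\mu(R)$, while $F_1\ge0$ is nonzero and supported in $(R+1,R+3)$. For $s>1$,
\begin{align*}
\Ra F&=2\pi\int_s^\infty(rF_0+s\omega_3F_1)\,dr,\\
\partial_s\Ra F&=-2\pi s\{F_0(s)+\omega_3F_1(s)\}+2\pi\omega_3\int_s^\infty F_1\,dr.
\end{align*}
Choose $\varepsilon_R$ so small that $y=\pi\partial_s\Ra F$ is positive for $s=R$ and $\omega_3\ge\frac12$. For $s>R+3$ we have $y<0$. By \eqref{z3}, $z_3$ is bounded uniformly in $R$. So \eqref{x0} gives $-k_0^2<x<0$ for all $s\ge R$, when $R$ is large.

Let $v$ lie in a small neighborhood of $(0,0,3R/2)$, and consider the cap $\{\omega:\omega\cdot v\ge R\}$. The smooth function $y(\omega,\omega\cdot v)$ is negative at the center of the cap and positive on its boundary. It therefore has a zero in the interior of every meridian, and $1/|y|$ is not integrable over the cap. On the cap, $x$ stays in a compact subset of $(-k_0^2,0)$. Hence $J\ge c_R/|y|$ there, by \eqref{BJ}.

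Near $v$ we have $F=\mu$. The scalar product of \eqref{flux} with $v$ is thus
$$
-\mu(v)\int_{S^2}J\,s^2\,\Ra F\,d\omega-\frac{\mu(v)}\pi\int_{S^2}J\,s\,y\,d\omega.
$$
The second integral is finite, because $J|y|\le\pi k_0^2/2$. The first has a nonnegative integrand and is infinite. So the integral in \eqref{BL} diverges at $v$.
\end{proof}

\end{document}
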